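\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remar}[prop]{Remark}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\HH}{{\mathfrak H}}
\newcommand{\SSS}{{\mathcal S}}
\newcommand{\ZZZ}{{\mathcal Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\tS}{\widetilde{\Sigma}}
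\newcommand{\tP}{\widetilde{\Pi}}
\newcommand{\tph}{\widetilde{\varphi}}

\begin{document}
\title[Special values for paramodular motives]{The conjectures of Deligne and Beilinson for paramodular motives of Calabi-Yau type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a paramodular newform of weight $3$, not a Gritsenko lift, and let $M(F)$ be its motive, with Hodge numbers $(1,1,1,1)$, in the cohomology of a Siegel threefold. We prove Deligne's conjecture for $M(F)$ up to an algebraic factor: the central value of the spin $L$-function is an algebraic multiple of the predicted determinant of periods.

When the level is not a square, as for the form $F_{79}$ of Golyshev and van Straten's conjecture, we obtain the same for every Dirichlet twist, and also the weak form of Beilinson's conjecture for $L'(1,F)$, again up to an algebraic factor.

The main step is to show that the homology of $M(F)$ is spanned by totally geodesic $3$-cycles.
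\end{abstract}

\maketitle

\section{Background and motivation}
Dummigan and Tornar\'ia \cite{DT} proved that the mod-$5$ Galois representation on $H^3$ of a Calabi-Yau threefold $\mathbf{Y}_{79}$, with $h^{3,0}=h^{2,1}=1$, comes from a paramodular form $F_{79}$ of weight $3$. Golyshev and van Straten \cite{GvS} conjecture that the two have the same $L$-function. One wants such an identity in order to study special values. The central value should be a determinant of periods, by Deligne's conjecture \cite{De}, and the derivative at $s=1$ should be a regulator, by Beilinson's \cite{Be}. See \cite{Ya}, \cite{GK} for work on these predictions for Calabi-Yau threefolds.

For the motive of an elliptic newform of weight $2$, the analogous statements follow from the theory of modular symbols and from Beilinson's theorem on modular units. Our purpose is to prove them for the motive of a paramodular form of weight $3$.

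Let $F\in S_3(K(N))$ be a newform which is not a Gritsenko lift. Let $L(s,F,\chi)$ be its spin $L$-function twisted by a Dirichlet character $\chi$. The only critical point is the centre $s=2$. The threefold $X=K(N)\backslash\HH_2$ is defined over $\Q$, and the $F$-eigenspace $M(F)$ in $H^3(X)$ has rank $4$ over the Hecke field, with Hodge types $(3,0),(2,1),(1,2),(0,3)$. Its Galois representations are those attached to $F$ \cite{We}.

Let $M_B$ and $M_{\dR}$ be its Betti and de Rham realisations, with coefficients extended to $\Qbar\subset\C$. Let $M_B^{\pm}$ be the eigenspaces of the involution $F_\infty$ induced by complex conjugation on $X(\C)$. Deligne's periods are the $2\times 2$ determinants
$$c^{\pm}=\det\left(M_B^{\pm}\otimes\C\longrightarrow (M_{\dR}/\Fil^2)\otimes\C\right)\in\C^\times/\Qbar^\times .$$

We shall refer to the condition
\begin{equation}\tag{$*$}
\text{$L(s,F,\chi_0)$ has sign $+1$ for some $\chi_0$ with $\chi_0^2=1$.}
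\end{equation}
It holds whenever $N$ is not a square, since a quadratic twist of conductor prime to $N$ multiplies the sign by $\chi_0(N)$.

\begin{thm}\label{deligne}
Let $F\in S_3(K(N))$ be any newform which is not a Gritsenko lift. Then
$$L(2,F,\chi)\in\Qbar\cdot(2\pi i)^4\,c^{\chi(-1)}$$
for $\chi$ trivial or quadratic. If $(*)$ holds, this is true for every Dirichlet character $\chi$.
\end{thm}

The function $L(s,F)$ has a simple zero at $s=1$. Beilinson's regulator, followed by projection to the $F$-eigenspace, is a map
$$r_F: H^4_{\mathcal M}(X,\Q(3))\otimes\Qbar\longrightarrow\mathrm{coker}\left(\Fil^3M_{\dR}\otimes\C\rightarrow M_B(2)^+\otimes\C\right).$$
The target is a line, with the $\Qbar$-structure $\mathcal B=\det(M_B(2)^+)\otimes(\Fil^3M_{\dR})^{-1}$.

\begin{thm}\label{beilinson}
If $(*)$ holds then there is a class $z\in H^4_{\mathcal M}(X,\Q(3))\otimes\Qbar$, constructed from modular units, such that $\Qbar\cdot r_F(z)=L'(1,F)\cdot\mathcal B$.
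\end{thm}

Both theorems rest on a substitute for modular symbols. Let $\mathcal P$ be the cone of positive definite real symmetric $2\times 2$ matrices. For $\gamma\in\GSp_4(\Q)^+$, the submanifold $\gamma(i\mathcal P)$ of $\HH_2$, modulo its stabiliser, is a Borel-Moore $3$-cycle on $X$. The integral of $F(Z)\,dZ$ over it is the central value of the Koecher-Maass series of $F|\gamma$.

\begin{thm}\label{span}
If $(*)$ holds then the cycles $\gamma(i\mathcal P)$ span the dual of $M_B$.
\end{thm}

\begin{cor}
The conclusions of all three theorems hold for $F_{79}$. If an algebraic correspondence over $\Q$ identifies $H^3(\mathbf{Y}_{79})$ with $M(F_{79})$, then Theorems \ref{deligne} and \ref{beilinson} hold with the periods and the motivic cohomology of $\mathbf{Y}_{79}$ in place of those of $X$.
\end{cor}
\begin{proof}
The level $79$ is not a square, and correspondences respect the comparison isomorphism, the Hodge filtration and the regulator.
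\end{proof}

\begin{remar}
The closest earlier work uses periods defined automorphically. Harris \cite{Ha}, and Loeffler, Pilloni, Skinner and Zerbes \cite{LPSZ}, express a \emph{product} of two critical values in terms of an ``occult'' period from coherent cohomology. Horawa and Prasanna \cite{HP} relate such a period to $c^{\pm}$ by assuming Deligne's conjecture. Yoshida \cite{Yo} worked out the period relations to be expected. Lemma \cite{Le1} computed regulators on Siegel threefolds with non-trivial coefficients, and his formula contains the occult period. The difficulty is that $c^+$ involves the rational structure on Betti cohomology, of which coherent methods see only the effect on $c^+c^-$.
\end{remar}

\begin{remar}
We do not show that the algebraic factors lie in the field predicted by Deligne, that $z$ is integral, or that $r_F$ is injective on the integral classes of $M(F)$. Nor do we construct the correspondence in the corollary, whose existence would follow from the conjectures of Golyshev-van Straten and Tate. We use Arthur's classification \cite{Ar}, and results such as \cite{GI} that depend on it.
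\end{remar}
\medskip

In \S 2 we introduce the cycles and reduce Theorem \ref{deligne} to two statements, about $c^+/c^-$ and $c^+c^-$. The argument is outlined in \S 3. After preparations on the metaplectic group in \S 4, Theorem \ref{span} is proved in \S 5. The ratio is found in \S 6 and the product in \S 7. Theorem \ref{beilinson} is deduced in \S 8.

\section{The motive of a paramodular form}
We write $a\sim b$ if $a=cb$ with $c\in\Qbar^\times$, and call a vector algebraic if it lies in the $\Qbar$-structure under discussion. For a group $A/\Q$ put $[A]=A(\Q)\backslash A(\A)$. Compact open subgroups are given rational volumes.

\subsection{Automorphic description}
Let $V=V_0\oplus\Q e\oplus\Q f$, where $e,f$ are isotropic with $(e,f)=1$, and $V_0$ has quadratic form $x^2+yz$. Let $G=\SO(V)\simeq\mathrm{PGSp}_4$. Let $K_\infty$ be the stabiliser of $i1_2\in\HH_2$, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and put $X_K=G(\Q)\backslash G(\A)/K_\infty K$. The involution $F_\infty$ is right translation by the non-identity component of the normaliser of $K_\infty$.

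Let $\Pi_f$ be the finite part of the representation generated by $F$. Its local components are generic and tempered \cite{Sc}, \cite{Ca}. It has a model over $\Qbar$, with an algebraic invariant hermitian form. By \cite{Ar}, \cite{Sc}, there are exactly two cuspidal representations with this finite part, each of multiplicity one:
$$\Pi^h=D^h\otimes\Pi_f,\qquad\Pi^w=D^w\otimes\Pi_f .$$
Here $D^h$ is the holomorphic and $D^w$ the generic discrete series of $G(\R)$, and $\Pi^w$ is the unique globally generic member of its near equivalence class. We write $\bullet$ for either of $h,w$. Each $D^\bullet$ is isomorphic to its twist by the sign character, and splits into two on $G(\R)^0$. Embeddings in $L^2([G])$ will always be isometric.

Evaluation at the new vector identifies $M=\mathrm{Hom}_{G(\A_f)}(\Pi_f,\varinjlim H^3(X_K))$ with $M(F)\otimes\Qbar$. One may equally use compact supports, and
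$$M_\C=\mathrm{Hom}_{K_\infty}(\wedge^3\mathfrak p,D^h)\oplus\mathrm{Hom}_{K_\infty}(\wedge^3\mathfrak p,D^w),$$
with types $(3,0),(0,3)$ in the first summand and $(2,1),(1,2)$ in the second \cite{We}. For $\alpha\in M_\C$ and $\xi\in\Pi_f$ we write $\alpha\otimes\xi$ for the resulting harmonic cusp form.

A quadratic character $\chi$, composed with the spinor norm, is a locally constant function on $X_K$, on which $F_\infty$ acts by $\chi(-1)$. Hence replacing $\Pi_f$ by $\Pi_f\otimes\chi$ leaves $M_B$ and $M_{\dR}$ unchanged, and multiplies $F_\infty$ by $\chi(-1)$. In Theorems \ref{deligne} and \ref{span} we may therefore replace $F$ by a quadratic twist.

\subsection{Periods and norms}
Give $M_\C$ the Hodge metric. Distinct types are orthogonal, and $\|\alpha\|^2=|\int_X\alpha\wedge\overline\alpha|$ for $\alpha$ of pure type. Let $\lambda_1,\lambda_2$ be a basis of the dual of $M_B^{\pm}$, let $\alpha_1,\alpha_2$ be an orthonormal basis of $M_\C^{\pm}$, and put
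$$\Delta^{\pm}=|\det(\lambda_i(\alpha_j))|.$$
Fix a generator $\omega$ of $\Fil^3M_{\dR}$, and a class $\eta$ of type $(1,2)$ representing an algebraic generator of $\Fil^1/\Fil^2$.

\begin{lem}\label{linalg}
$\displaystyle (c^{\pm})^2\sim\pi^{-6}\,\frac{\Delta^{\mp}}{\Delta^{\pm}}\,\frac{\|\omega\|^2}{\|\eta\|^2}.$
\end{lem}
\begin{proof}
The pairing $\int_X\alpha\wedge\alpha'$ is algebraic on $M_B$, and is $(2\pi i)^3$ times an algebraic pairing on $M_{\dR}$. Since $F_\infty$ reverses orientation, $M_B^+$ and $M_B^-$ are isotropic and dual to each other. This duality is unitary for the Hodge metric, so $\Delta^+\Delta^-\sim1$.

Extend $\omega_1=\omega$ to a basis $\omega_1,\omega_2$ of $\Fil^2M_{\dR}$, which is dual to $M_{\dR}/\Fil^2$. Then
\begin{equation}\label{cdet}
c^{\pm}\sim\pi^{-6}\det(\lambda_i(\omega_j^{\mp})),
\end{equation}
where $\omega_j^{\mp}$ is the projection to $M_\C^{\mp}$ and the $\lambda_i$ are a basis of the dual of $M_B^{\mp}$. We may replace $\omega_2$ by its $(2,1)$-component, whose norm is $\sim\pi^3/\|\eta\|$. The two projections are then orthogonal, so $|c^{\pm}|\sim\pi^{-3}\Delta^{\mp}\|\omega\|/\|\eta\|$.

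Finally $c^\pm\sim|c^\pm|$. For the Hecke field is totally real, and if the bases are chosen over it then $F_\infty\omega_j=\overline{\omega}_j$, so the entries in \eqref{cdet} are all real or all imaginary.
\end{proof}

\subsection{Geodesic cycles}
Let $H_0=\SO(V_0)$, and let $a(t)\in G$ multiply $e$ by $t$ and $f$ by $t^{-1}$. Then $H=H_0\times\{a(t)\}$ is the Levi subgroup of the Siegel parabolic, and the $H(\R)^0$-orbit of $i1_2$ is $i\mathcal P$. For a Dirichlet character $\mu$, to be chosen in \S 5, and a cusp form $\varphi$, put
$$P(\varphi)=\int_{[H]}\varphi(h_0a(t))\,\mu(t)\,dh_0\,d^\times t.$$

Let $u$ generate $\wedge^3(\mathfrak p\cap\mathfrak h)$. Let $\alpha^\bullet\in\mathrm{Hom}_{K_\infty}(\wedge^3\mathfrak p,D^\bullet)$ be a unit vector with $F_\infty\alpha^\bullet=-\alpha^\bullet$, and put $v^\bullet=\alpha^\bullet(u)$. The adelic cycle attached to $H$, weighted by $\mu$, maps properly to $X_K$. So for algebraic $\xi\in\Pi_f$, integration of $\alpha\otimes\xi$ over it is an algebraic functional $\lambda_\xi$ of $\alpha\in M_B$. Since $\xi$ is a combination of translates of the new vector, $\lambda_\xi$ is a combination of the cycles of Theorem \ref{span}. We have
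\begin{equation}\label{Plambda}
P^\bullet(\xi):=P(v^\bullet\otimes\xi)=c_0\,\lambda_\xi(\alpha^\bullet),
\end{equation}
where $c_0$ depends only on the choice of measures.

The non-identity component of $H_0(\R)$ contains an element $k$ which induces $F_\infty$ and sends $u$ to $-u$. Hence $\lambda_\xi$ vanishes on $M_B^+$.

\begin{lem}\label{multone}
Let $\ell$ be a continuous functional on the smooth vectors of $D^\bullet$, invariant under $H_0(\R)\times a(\R_{>0})$. If $\ell(v^\bullet)=0$ then $\ell=0$.
\end{lem}
\begin{proof}
Write $\alpha^\bullet=\alpha-F_\infty\alpha$ with $\alpha$ of type $(3,0)$ or $(1,2)$. Then $v^\bullet=\alpha(u)+k\alpha(u)$, so $\ell(\alpha(u))=0$. The formula $g\mapsto\ell(g\alpha(\cdot))$ defines a closed, real analytic, $H(\R)^0$-invariant form $\rho$ on $\HH_2$, whose pull-back to $i\mathcal P$ is zero. It suffices to show that $\rho=0$. For then $\ell$ kills one summand of $D^\bullet|_{G(\R)^0}$, and by $k$-invariance also the other. In type $(3,0)$ this is clear, as $\rho$ is holomorphic and $i\mathcal P$ is totally real.

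In type $(1,2)$, use coordinates $Z=\left(\begin{smallmatrix}w_0+w_1&w_2\\w_2&w_0-w_1\end{smallmatrix}\right)$, put $x_j=\mathrm{Re}\,w_j$, and write
$$\rho=\sum_{i,l\bmod 3}S_{il}\,dw_i\wedge d\overline w_{l+1}\wedge d\overline w_{l+2}.$$
The minimal $K_\infty$-type is the $5$-dimensional constituent of $\wedge^{1,2}$, so $\rho$ is a section of the corresponding subbundle. At $i1_2$ the metric is $\sum|dw_j|^2$, and $K_\infty$ preserves $dw_0^2-dw_1^2-dw_2^2$ up to scalars. So the fibre there consists of the symmetric $S$ with $S_{00}=S_{11}+S_{22}$. Invariance under the rotations of $(w_1,w_2)$ gives $S(i1_2)=\diag(2b,b,b)$. The pull-back to $i\mathcal P$ is a non-zero multiple of $\tr S=4b$, so $b=0$. By homogeneity $S$ vanishes along $i\mathcal P=\{x=0\}$.

Suppose that it vanishes there to finite order $m\geq1$. Let $S^{(m)}(x)\neq0$ be its leading term at $\mathrm{Im}\,Z=1_2$, which takes values in the fibre just described. The lowest order terms of $\partial\rho=0$ and $\overline\partial\rho=0$ involve only derivatives in $x$, and read
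$$\partial_jS^{(m)}_{il}=\partial_iS^{(m)}_{jl},\qquad\sum_l\partial_lS^{(m)}_{il}=0 .$$
So $S^{(m)}$ is the Hessian of a rotation invariant form $q(x)$ of degree $m+2$, with $(\partial_0^2+\partial_1^2+\partial_2^2)q=0$. The condition on the fibre gives $(\partial_0^2-\partial_1^2-\partial_2^2)q=0$. Thus $q$ is harmonic and radial in $(x_1,x_2)$, so depends only on $x_0$, and $\partial_0^2q=0$. This contradicts $m+2\geq3$.
\end{proof}

Hence there is a functional $\ell^\bullet$ as in the lemma, independent of $\Pi_f$, such that
\begin{equation}\label{Pfactor}
P(v\otimes\xi)=\ell^\bullet(v)\,P^\bullet(\xi)\quad\text{for all } v\in D^\bullet .
\end{equation}

\section{An outline of the proof of Theorem \ref{deligne}}
If $(*)$ fails then all the quadratic twists vanish at $s=2$, and there is nothing to prove. So we assume $(*)$. After a twist we shall find $d<0$ such that $L^+=L(2,F)$ and $L^-=L(2,F,\chi_d)$ are both non-zero, where $\chi_d$ is the character of $\Q(\sqrt d)$. By Lemma \ref{linalg}, what we need is
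$$\frac{\Delta^-}{\Delta^+}\sim\frac{L^+}{L^-}\qquad\text{and}\qquad\frac{\|\omega\|^2}{\|\eta\|^2}\sim\pi^{-2}L^+L^- .$$
The second relation can be assembled from known formulas for Petersson norms.

For the first, we do not try to evaluate the individual integrals $P^\bullet(\xi)$. As in Shintani's lift, they are Fourier coefficients of theta lifts, here to $\Mp_4$. As in Waldspurger's work on $\Mp_2$ \cite{Wa}, one metaplectic representation can be a lift in two ways, for different additive characters. The lift of $\Pi^h$ is also a lift of $\Pi^w\otimes\chi_d$, and the lift of $\Pi^w$ is also a lift of $\Pi^h\otimes\chi_d$. So the period matrices defining $\Delta^-$ and $\Delta^+$ have the same two columns, in the opposite order and differently scaled. The Rallis inner product formula gives the product of the two scale factors. The archimedean constants cancel, because the two columns are exchanged.

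This says nothing unless the determinants are non-zero, which is Theorem \ref{span}. In weight $3$ their entries are central values of Dirichlet series with no Euler product, so they cannot be examined one at a time. We put infinitely many of them into a new Dirichlet series, which is the integral of a form on $\Mp_4$ against two Eisenstein series of half-integral weight. It has a pole, whose residue is a Whittaker coefficient times a value of the degree-$5$ $L$-function at the edge of the critical strip. The holomorphic and generic forms give poles for different Eisenstein series, and this separates the two columns. The idea resembles the use of first moments to find non-vanishing quadratic twists for $\GL_2$.

\section{Theta lifts to the metaplectic group}
In $\Sp_4$ put $m(A)=\diag(A,{}^tA^{-1})$, $m(a,b)=m(\diag(a,b))$ and $n(X)=\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$. We embed $\SL_2\times\SL_2$ so that its upper unipotent subgroups $N_1,N_2$ have coordinates $X_{11},X_{22}$. Let $\psi$ be the standard character of $\A/\Q$. A form $\tph$ on $\Mp_4(\A)$ has Fourier coefficients
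$$\tph_T(g)=\int\tph(n(X)g)\,\psi(-\tr\,TX)\,dX.$$
For $n\in\Q^\times$ it also has a Whittaker coefficient $W_n$, for the character $n(X)\,m\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)\mapsto\psi(x+nX_{22})$. A representation is \emph{$n$-generic} if $W_n$ is non-zero on it. We use the same word locally, and for $\SL_2$. For a cusp form, Fourier expansion along the Klingen radical gives the constant term along $N_1$:
\begin{equation}\label{PS}
\tph^{N_1}(g)=\sum_{\gamma\in N_2(\Q)\backslash\SL_2(\Q)}\ \sum_{n\in\Q^\times}W_n((1,\gamma)g).
\end{equation}

Let $\theta_m$ denote the theta lift from $G$ to $\Mp_4$ for the character $x\mapsto\psi(mx)$, with the Weil representation realised on $\SSS(V(\A)^2)=\SSS_\infty\otimes\SSS_f$. Let $\Sigma$ be a quadratic twist of $\Pi^h$ or $\Pi^w$, with spin $L$-function $L(s,\Sigma)$. Its lifts are cuspidal by the tower property, since it is tempered. We need the following known facts.

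\begin{enumerate}
\item[(T1)] (Rallis inner product formula; \cite{GQT}, \cite[\S 2]{FM}.) For $y\in\Sigma_\infty\otimes\SSS_\infty$ and $x\in\Sigma_f\otimes\SSS_f$,
$$\|\theta_m(y\otimes x)\|^2=C\,L(2,\Sigma)\,Z_\infty(y)\,Z_f(x),$$
with $C$ an absolute constant. Here $Z_v$ is the non-zero hermitian form given by the convergent integrals $\int_{G(\Q_v)}\langle g\xi,\xi'\rangle\langle g\phi,\phi'\rangle dg$, and $Z_f=\prod_p\zeta_p(2)\zeta_p(4)L_p(2,\Sigma)^{-1}Z_p$. The quotient of $\Sigma_v\otimes\SSS_v$ by the radical of $Z_v$ is the irreducible local lift $\theta_m(\Sigma_v)$. If $\theta_m(\Sigma)\neq0$, it is the tensor product of these.
\item[(T2)] (\cite{GS}, \cite{AB}.) Each $\theta_m(\Sigma_v)$ is tempered, and generic for some character. (At infinity the Harish-Chandra parameters are $(\frac32,-\frac12)$ and $(\frac12,-\frac32)$, those of the two large discrete series.) For almost all $p$ it is a unitary principal series, and $\theta_m(\Sigma_p)\simeq\theta_n(\Sigma_p\otimes\chi_{mn})$.
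\item[(T3)] Let $\tS$ be irreducible cuspidal, and nearly equivalent to $\otimes_v\theta_m(\Pi^w_v\otimes\chi_v)$, with $\chi^2=1$. Then $\tS$ is $m$-generic if and only if $\tS=\theta_m(\Pi^w\otimes\chi)$. Indeed $\tS$ is $m$-generic exactly when its lift to $G$ is non-zero and generic \cite{Fu}, and lifting back recovers $\tS$ \cite{JS}.
\item[(T4)] (\cite{Fu}.) For non-square $d$, $\theta_m(\Sigma)$ is $md$-generic if and only if $\Sigma$ has a non-zero Bessel period for $\Q(\sqrt d)$, with the trivial character of the torus.
\end{enumerate}

The forms $Z_p$ take algebraic values on algebraic vectors. For $Z_p$ is the value, at a point of convergence, of a doubling zeta integral. This is a power series in $p^{-s}$ with algebraic coefficients, and also a rational function. So $\theta_m(\Sigma_f)$ inherits a $\Qbar$-structure from $\Sigma_f\otimes\SSS_f$.

The first step of the next proof is in the manner of Howe and Li \cite{Li}.

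\begin{lem}\label{generic}
Let $\tS$ be a genuine irreducible cuspidal representation of $\Mp_4(\A)$. Suppose that each $\tS_v$ is generic for some character, and is a unitary principal series for $v$ outside a finite set $S\ni\infty$. Then $\tS$ is $n$-generic for some $n$.
\end{lem}
\begin{proof}
Let $\mathcal T$ be the set of $T$ such that $\tph_T\neq0$ for some $\tph\in\tS$. It is stable under $\GL_2(\Q)$. By \eqref{PS} it suffices to find an isotropic $T\in\mathcal T$.

Let $v\in S$. Conjugate a Whittaker functional by the Weyl element of the second $\SL_2$. The result $\lambda$ transforms under $X_{11},X_{12}$ by $\psi(2cX_{12})$ for some $c\neq0$. The Fourier transform of $X\mapsto\lambda(n(X)\xi)$ is therefore supported on $\{T_{11}=0,\ T_{12}=c\}$, inside the open set $\Omega_v$ of split non-degenerate forms. So there is a Schwartz function $f_v(X)$, with $\widehat f_v$ supported in $\Omega_v$, which acts non-trivially on $\tS_v$.

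Let $f=\prod_{v\in S}f_v$, and choose $\tph$ with $\tS(f)\tph\neq0$. As $\Sp_4(\Q)$ is dense in $\prod_{v\in S}\Sp_4(\Q_v)$, we may translate $\tph$ away from $S$ so that
$$0\neq(\tS(f)\tph)(1)=\sum_T\widehat f(T)\,\tph_T(1).$$
Hence $\mathcal T$ contains some $\diag(m,n)$, with $-mn$ a non-zero square at every $v\in S$.

Let $\mathcal H$ be the Klingen radical, a Heisenberg group, and let $\Theta_\phi$ be the theta functions of the Weil representation $\omega_m$ of $\Mp_2\ltimes\mathcal H$ on $\SSS(\A)$. The Fourier-Jacobi coefficients
$$g\mapsto\int_{[\mathcal H]}\tph(u(1,g))\,\overline{\Theta_\phi(ug)}\,du$$
span an invariant space $\mathcal F$ of rapidly decreasing functions on $[\SL_2]$. Unfolding $\Theta_\phi$ shows that their $n'$-th Fourier coefficients at the identity are
$$\int_\A\tph_{\diag(m,n')}\left(m\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)\right)\overline{\phi(r)}\,dr .$$
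So the $n'$-th coefficient is non-zero on $\mathcal F$ if and only if $\diag(m,n')\in\mathcal T$. If this happens for $n'=0$ we are done. Otherwise the $L^2$-closure of $\mathcal F$ is a sum of cuspidal representations, one of which, say $\tau$, is $n$-generic.

We claim that every $\tau_v$ is $(-m)$-generic. For $v\in S$ this follows from the choice of $m,n$. For $p\notin S$, there is a non-zero form on $\tS_p\otimes\overline\omega_m\otimes\overline\tau_p$ invariant under $\SL_2\ltimes\mathcal H$. Write $\tS_p$ as induced from the Siegel parabolic, from a unitary principal series $\sigma$ of $\GL_2$. The group $\SL_2\ltimes\mathcal H$ has two orbits on Lagrangian planes. The closed one contributes nothing, as the centre of $\mathcal H$ acts trivially on the corresponding quotient. A stabiliser in the open one is generated by $X_{22}$, $X_{12}$ and the torus $m(1,a)$. Here $X_{22}$ acts trivially on $\sigma$, and $X_{12}$ acts through a unipotent subgroup of $\GL_2$. On $\overline\omega_m=\SSS(\Q_p)$ they act by $\psi(-mr^2X_{22}-2mrX_{12})$ at the point $r$.

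There are two cases. If the resulting form is non-zero on $\SSS(\Q_p^\times)$, then the fibre at $r=1$ shows that $\tau_p$ is $(-m)$-generic. If not, it factors through $r=0$, and pairs the Jacquet modules of $\sigma$ and $\overline\tau_p$. The torus acts with real exponents in $\frac12+\Z$ on each of the Jacquet module of $\sigma$, the fibre at $r=0$, and the square root of the modulus of the Siegel parabolic. The modulus of the stabiliser has an integral exponent. So $\overline\tau_p$ embeds in a principal series of $\SL_2(\Q_p)$ with real exponent in $\frac12+\Z$. This is irreducible and generic for all characters, which proves the claim.

The conjugate of $\tau$ by $\diag(-m/n,1)\in\GL_2(\Q)$ is cuspidal and globally $(-m)$-generic. It is isomorphic to $\tau$, since a local packet of $\SL_2$ has only one $(-m)$-generic member. By multiplicity one \cite{Ra} it equals $\tau$. The vanishing of a Fourier coefficient is a closed condition in $L^2$, so $\diag(m,-m)\in\mathcal T$.
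\end{proof}

\begin{prop}\label{twolifts}
If $(*)$ holds then some quadratic twist of $F$ has non-zero central value. If $L(2,F)\neq0$ then there is $d<0$ such that $L(2,F,\chi_d)\neq0$, $\Pi^h$ has a non-zero Bessel period for $\Q(\sqrt d)$, and
$$\tP^h:=\theta_1(\Pi^h)=\theta_d(\Pi^w\otimes\chi_d),\qquad\tP^w:=\theta_1(\Pi^w)=\theta_d(\Pi^h\otimes\chi_d).$$
Moreover $\tP^w$ is $1$-generic, while $\tP^h$ is $d$-generic and not $1$-generic.
\end{prop}
\begin{proof}
Twist so that the sign is $+1$. By the multiplicity formula of Gan and Ichino \cite{GI}, $\otimes_v\theta_1(\Pi^w_v)$ then occurs in the discrete spectrum. Being tempered, it is cuspidal. By Lemma \ref{generic} it is $n$-generic for some $n$, so by (T3) it equals $\theta_n(\Pi^w\otimes\chi_n)$. Now (T1) gives $L(2,F,\chi_n)\neq0$.

Suppose that $L(2,F)\neq0$, so that $\tP^h$ and $\tP^w$ are non-zero. By (T3), the second is $1$-generic and the first is not. By Lemma \ref{generic}, $\tP^h$ is $d$-generic for some non-square $d$. Then (T3) gives $\tP^h=\theta_d(\Pi^w\otimes\chi_d)$, whence $L(2,F,\chi_d)\neq0$.

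By (T4), $\Pi^h$ has a Bessel period for $\Q(\sqrt d)$, and $d<0$ because holomorphic cusp forms have only definite Fourier coefficients. Since $\chi_d$ is trivial on the Bessel subgroup, $\Pi^h\otimes\chi_d$ has the same period. So $\theta_d(\Pi^h\otimes\chi_d)$ is $1$-generic by (T4), and equals $\tP^w$ by (T3).
\end{proof}

In \S\S 5--7 we assume, as we may, that $L(2,F)\neq0$, and we fix such a $d$.

\section{Proof of Theorem \ref{span}}
The representations $\tP^h$ and $\tP^w$ have the same finite part $\tP_f$. The metaplectic cover splits canonically over $m(\SL_2)$, hence over the torus $t(a)=m(a,a^{-1})$. The central element $t(-1)$ acts on $\tP^\bullet_v$ by a sign $\epsilon_v$, and $\prod_v\epsilon_v=1$. Choose a Dirichlet character $\mu$ with $\mu_p(-1)=\epsilon_p$ for all $p$, and hence also at infinity. Multiplying by a cubic character if necessary, we may suppose that $\mu^2\neq1$.

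\begin{prop}\label{indep}
The functionals $P^h$ and $P^w$ on $\Pi_f$ are linearly independent.
\end{prop}

By \eqref{Plambda}, this says that the $\lambda_\xi$ span the dual of $M_B^-$. Applied to the twist by $\chi_d$, it gives the dual of $M_B^+$. So it implies Theorem \ref{span}.

\subsection{Cycle integrals as Fourier coefficients}
Let $T_0=\frac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For a cusp form $\tph$ on $\Mp_4$ put
$$\beta(\tph)=\int_{\Q^\times\backslash\A^\times}\tph_{T_0}(t(a))\,\mu(a)\,d^\times a .$$

\begin{lem}\label{pullback}
Let $\Sigma=D^\bullet\otimes\Sigma_f$ be a quadratic twist of $\Pi^\bullet$, and define $P^\bullet$ on $\Sigma_f$ as in \eqref{Plambda}. Then
$$\beta(\theta_m(y\otimes x))=b_m(y)\,P^\bullet(\xi_x),$$
where $\xi_x\in\Sigma_f$ is independent of $\bullet$, is algebraic when $x$ is, and
$$b_m(v\otimes\phi)=\int_{H_0(\R)\backslash G(\R)}\phi(g^{-1}e,m^{-1}g^{-1}f)\,\ell^\bullet(gv)\,dg .$$
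\end{lem}
\begin{proof}
By Witt's theorem, the terms of the theta kernel contributing to the $T_0$-th coefficient form the $G(\Q)$-orbit of $(e,m^{-1}f)$, whose stabiliser is $H_0$. The torus of $\Mp_4$ acts by $\phi(x_1,x_2)\mapsto\phi(ax_1,a^{-1}x_2)$, which on this pair agrees with the action of the centre of $H$. So the value of $\beta$ on the lift of $\varphi\otimes\phi$ is
$$\int_{H_0(\A)\backslash G(\A)}\phi(g^{-1}e,m^{-1}g^{-1}f)\,P(g\varphi)\,dg .$$
The orbit is closed in $V^2$, and $\int_{[H]}|\varphi(hg)|dh$ has moderate growth in $g$. So this converges absolutely, and the integral over the finite adeles is a finite sum. Now apply \eqref{Pfactor}.
\end{proof}

In particular $\beta|_{\tP^\bullet}$ is a tensor product $\beta^\bullet_\infty\otimes\beta_f^\bullet$. To prove Proposition \ref{indep} it suffices to show that both restrictions are non-zero, and that $\beta^h_f$ and $\beta^w_f$ are not proportional.

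\subsection{Two Eisenstein series}
Fix $n\in\Q^\times$. In the Weil representation $\omega_{-n}$ of $\Mp_2$ attached to $-nx^2$, the diagonal torus acts by $\phi(x)\mapsto\gamma(a)|a|^{1/2}\phi(ax)$, for a genuine character $\gamma$. Let $E_1(g,s)$ and $E_2(g,s)$ be Eisenstein series on $\Mp_2$, attached to $K$-finite standard sections $f_1,f_2$ transforming by
$$\mu(a)\gamma(a)|a|^{s+1}\quad\text{and}\quad\gamma(a)|a|^{s+1}$$
respectively. Since $\mu^2\neq1$, $E_1$ is holomorphic at $s=\frac12$. There $E_2$ has at most a simple pole, and its residues are the theta functions $\vartheta_\phi$ of $\omega_{-n}$, for $\phi$ even at every place \cite{GPS}. For $K$-finite $\tph\in\tP^\bullet$ put
$$I(s)=\int_{[\SL_2]^2}\tph(g_1,g_2)\,E_1(g_1,s)\,E_2(g_2,s)\,dg_1\,dg_2 .$$

\begin{lem}\label{pole}
$I(s)$ has a pole at $s=\frac12$, for some choice of data, if and only if $\tP^\bullet$ is $n$-generic.
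\end{lem}
\begin{proof}
The residue is $R(\frac12)$, where $R(s)=\int\tph(g_1,g_2)E_1(g_1,s)\vartheta_\phi(g_2)$. For large $s$, unfold $E_1$, insert \eqref{PS}, and unfold in $g_2$. Only the $W_{nx^2}$ with $x\in\Q^\times$ survive, and $W_{nx^2}(g)=W_n(m(x,x)g)$. The sum over $x$ collapses with the rational torus of the first factor, leaving
$$R(s)=\int_{N_1N_2(\A)\backslash\SL_2(\A)^2}W_n(g_1,g_2)\,f_1(g_1,s)\,\omega_{-n}(g_2)\phi(1)\,dg_1\,dg_2 .$$
This is zero unless $\tP^\bullet$ is $n$-generic. If it is, uniqueness of Whittaker models gives $R=\prod_vR_v$.

At an unramified prime we use the formula of Bump, Friedberg and Hoffstein \cite{BFH}. Let $\mathsf s_{k,l}$ be given by Weyl's character formula for $\Sp_4(\C)$, evaluated at the Satake parameter of $\Pi_p\otimes\chi_n$. Apart from a Weil index, which is cancelled by the two factors $\gamma$, the value $W_n(m(p^k,p^l))$ is
$$p^{-2k-l}\left(\mathsf s_{k,l}-p^{-1/2}(\mathsf s_{k-1,l}+\mathsf s_{k,l-1})+p^{-1}\mathsf s_{k-1,l-1}\right)$$
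for $k\geq l\geq0$, and is zero otherwise. So $R_p(s)$ is the sum of the bracket multiplied by $(\mu(p)p^{-s-1})^kp^{l/2}$. The sum over $l$ telescopes, and $\mathsf s_{k,-1}=\mathsf s_{k-1,k}=0$. Hence
$$R_p(s)=\sum_{k\geq0}\mathsf s_{k,k}\,(\mu(p)p^{-s-1/2})^k=\frac{L_p(s+\frac12,F,\mathrm{st}\otimes\mu)}{L_p(2s+1,\mu^2)},$$
where $\mathrm{st}$ denotes the degree-$5$ $L$-function. The numerator is a twisted exterior square $L$-function for $\GL_4$, divided by $L(s+\frac12,\mu)$. By \cite{Sha}, the product over unramified $p$ does not vanish at $s=\frac12$.

At the remaining places, temperedness gives
$$|W_n(m(a_1,a_2)k)|\leq|a_1|^{2-\varepsilon}|a_2|\,\Phi(a_1/a_2,a_2)$$
for $k$ in a maximal compact subgroup, with $\Phi$ rapidly decreasing. At infinity the bound is continuous in the smooth vector \cite[\S 15.2]{Wl}. So $R_v(s)$ converges for $\mathrm{Re}\,s>-\frac12$, and in showing that $R_v(\frac12)$ can be non-zero we may use smooth data.

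Suppose that it is always zero. Varying $f_1$, we find that for all $W_n$ and all even $\phi$,
$$\int_{\Q_v^\times}\int_{N_2\backslash\SL_2}W_n(m(a,1)(1,g))\,\omega_{-n}(g)\phi(1)\,\mu\gamma(a)\,|a|^{-1/2}\,dg\,d^\times a=0 .$$
Translating $W_n$ by $\mathcal H$ multiplies the integrand by an arbitrary additive character of the row vector $a\cdot(0,1)g$. By Fourier inversion, the integral over the set where this vector is $(0,1)$ vanishes. That is the integral of $\phi(a)$, times a power of $|a|$, against $W_n(m(a,a))\mu(a)\gamma(a)^2$. The last function is even, because $\mu_v(-1)=\epsilon_v$. So it is zero, and $W_n(1)=0$ for every $W_n$, which is absurd.
\end{proof}

Now unfold both Eisenstein series instead. The constant term of $\tph$ along $N_1N_2$ is $\sum_{q\in\Q^\times}\tph_{T_0}(m(q,1)g)$, and $f_1f_2$ transforms under $t(a)$ by $\mu(a)$. So for large $s$,
\begin{equation}\label{unfold}
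I(s)=\int_{t(\A^\times)N_1N_2(\A)\backslash\SL_2(\A)^2}\beta(g\tph)\,(f_1f_2)(g,s)\,dg=I^\bullet_\infty(s)\,I^\bullet_f(s)
\end{equation}
for factorisable data, where the two factors are formed with $\beta^\bullet_\infty$ and $\beta^\bullet_f$. Taking $n=d$ and $n=1$ in Lemma \ref{pole}, we see that $\beta$ is non-zero on both $\tP^h$ and $\tP^w$.

\begin{lem}\label{arch}
$I^\bullet_\infty(s)$ is holomorphic for $\mathrm{Re}\,s>-\frac12$, and $I_\infty^\bullet(\frac12)\neq0$ for some $K$-finite data.
\end{lem}
\begin{proof}
Let $\mathcal V$ be the space of $K$-finite vectors in $\tP_\infty^\bullet$, and $\mathfrak n$ the Lie algebra of the $n(X)$. For $v\in\mathcal V$ and $y\in\R^\times$ put $w_v(y)=\mu\gamma(y)\,\beta^\bullet_\infty(m(y,1)v)$. By the Iwasawa decomposition, the $I^\bullet_\infty(s)$ span the same space as the integrals $\int w_v(y)|y|^{s-1}d^\times y$. We have
$$w_{Xv}(y)=2\pi iX_{12}\,y\,w_v(y)\quad(X\in\mathfrak n),\qquad|w_v(y)|\leq\nu(v)\max(|y|,|y|^{-1})^c,$$
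for some $c$ and some Sobolev norm $\nu$. Since $v$ is an analytic vector, $\nu(X^jv)\ll C^jj!$. Hence $w_v$ decays exponentially as $|y|\to\infty$.

For $y>0$ we may replace $m(y,1)$ by the central element $m(\sqrt y,\sqrt y)$ of the Levi subgroup, whose modulus is $y^3$. By temperedness, its infinitesimal generator is killed on $\mathcal V/\mathfrak n\mathcal V$ by a polynomial $Q$ whose roots have real part at least $\frac32$. Thus $Q(y\frac d{dy})w_v=y\,w_{v'}$ for some $v'\in\mathcal V$. Solving this equation repeatedly improves the exponent $-c$ at $y=0$, until $w_v(y)=O(y^{3/2-\varepsilon})$. Negative $y$ are treated by translating $v$. This gives the convergence.

If all the integrals vanished at $s=\frac12$, then applying this to the $X^jv$ would show that all moments of $w_v(y)|y|^{-1/2}d^\times y$ vanish. By the exponential decay $w_v=0$ for all $v$, contrary to $\beta_\infty^\bullet\neq0$.
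\end{proof}

\begin{proof}[Proof of Proposition \ref{indep}]
Suppose, after scaling, that $\beta^h_f=\beta^w_f$. Take $n=1$, and choose factorisable data for $\tP^w$ such that the integral $I^w(s)$ has a pole at $s=\frac12$. For $\tP^h$ take the same finite data, and archimedean data with $I^h_\infty(\frac12)\neq0$. By \eqref{unfold},
$$I^w(s)\,I^h_\infty(s)=I^h(s)\,I^w_\infty(s).$$
The left side has a pole at $s=\frac12$. The right side does not, since $\tP^h$ is not $1$-generic. This is a contradiction.
\end{proof}

\section{The ratio of the periods}
\begin{prop}\label{ratio}
$\Delta^-/\Delta^+\sim L^+/L^-$.
\end{prop}
\begin{proof}
Let $\Pi'_f=\Pi_f\otimes\chi_d$. By \S 5, there are algebraic $x_1,x_2\in\Pi_f\otimes\SSS_f$ such that the $2\times2$ matrix $\mathbf P=(P^\bullet(\xi_{x_i}))$ is invertible. By Proposition \ref{twolifts}, $\theta_1(\Pi_f)\simeq\theta_d(\Pi_f')$, and the isomorphism can be scaled to be defined over $\Qbar$. Choose algebraic $x_1',x_2'\in\Pi'_f\otimes\SSS_f$ whose images correspond to those of $x_1,x_2$, and let $\mathbf P'=(P^\bullet(\xi_{x'_i}))$.

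Similarly $\theta_1(D^h)\simeq\theta_d(D^w)$. Choose $y\in D^h\otimes\SSS_\infty$ with $b_1(y)\neq0$, and $y'\in D^w\otimes\SSS_\infty$ with corresponding image.

We get a second such pair by complex conjugation. Let $\delta=\sqrt{|d|}$. Since $D^\bullet$ is self-dual, it has an antilinear equivariant isometry $v\mapsto\overline v$. Define
$$j(v\otimes\phi)=\overline v\otimes\phi^*,\qquad\phi^*(x_1,x_2)=\overline{\phi(\delta x_1,-\delta x_2)} .$$
Without the minus sign, this would be an antilinear intertwining map between the Weil representations for $m=1$ and $m=d$. The minus sign is, up to a scalar, the action of $m(1,-1)$, both in $j$ and in $j^{-1}$. It follows that the images of $j^{-1}y'$ and $jy$ correspond, up to a scalar, under $\theta_1(D^w)\simeq\theta_d(D^h)$. Clearly
\begin{equation}\label{Zsym}
Z_\infty(jy)\sim Z_\infty(y),\qquad Z_\infty(j^{-1}y')\sim Z_\infty(y').
\end{equation}
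By Lemma \ref{multone}, $v\mapsto\overline{\ell^\bullet(\overline v)}$ is a multiple of $\ell^\bullet$, and conjugating twice shows that the multiplier has modulus $1$. Also $\phi^*(g^{-1}e,d^{-1}g^{-1}f)$ is the conjugate of $\phi(g^{-1}a(\delta)e,g^{-1}a(\delta)f)$, and $\ell^\bullet$ is invariant under $a(\delta)$. Hence
\begin{equation}\label{bsym}
|b_d(jy)|=|b_1(y)|,\qquad|b_1(j^{-1}y')|=|b_d(y')|.
\end{equation}

By Proposition \ref{twolifts} and Schur's lemma, there are $\kappa_1,\kappa_2\in\C^\times$ such that, for $i=1,2$,
\begin{equation}\label{kappa}
\theta_1(y\otimes x_i)=\kappa_1\theta_d(y'\otimes x_i'),\qquad\theta_1(j^{-1}y'\otimes x_i)=\kappa_2\theta_d(jy\otimes x_i').
\end{equation}
Apply $\beta$. By Lemma \ref{pullback},
\begin{align*}
b_1(y)\,P^h(\xi_{x_i})&=\kappa_1\,b_d(y')\,P^w(\xi_{x_i'}),\\
b_1(j^{-1}y')\,P^w(\xi_{x_i})&=\kappa_2\,b_d(jy)\,P^h(\xi_{x_i'}).
\end{align*}
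The first equation shows that $b_d(y')\neq0$. Then \eqref{bsym} gives $|\det\mathbf P|=|\kappa_1\kappa_2|\,|\det\mathbf P'|$, so $\mathbf P'$ is invertible too. Since $\chi_d$ is odd, the minus part of the motive of $\Pi_f'$ is $M^+$. So by \eqref{Plambda},
$$\frac{\Delta^-}{\Delta^+}\sim\frac{|\det\mathbf P|}{|\det\mathbf P'|}=|\kappa_1\kappa_2| .$$

Now take norms in \eqref{kappa}. By (T1) and the algebraicity of $Z_f$,
$$|\kappa_1|^2\sim\frac{L^+Z_\infty(y)}{L^-Z_\infty(y')},\qquad|\kappa_2|^2\sim\frac{L^+Z_\infty(j^{-1}y')}{L^-Z_\infty(jy)} .$$
By \eqref{Zsym}, their product is $\sim(L^+/L^-)^2$.
\end{proof}

\section{The product of the periods}
\subsection{The holomorphic form}
\begin{lem}\label{holnorm}
$\|\omega\|^2\sim\pi^{-1}L(1,F,\Ad)/(L^+L^-)$.
\end{lem}
\begin{proof}
Let $B$ be the Bessel period for $\Q(\sqrt d)$, attached to a matrix $T>0$. It is non-zero on $\Pi^h$. So by Furusawa and Morimoto \cite[Theorem 1]{FM}, for factorisable $\varphi\in\Pi^h$ and large $S$,
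$$\frac{|B(\varphi)|^2}{\langle\varphi,\varphi\rangle}\sim\frac{\zeta(2)\zeta(4)\,L^+L^-}{L(1,F,\Ad)\,L(1,\chi_d)}\prod_{v\in S}A_v .$$
Here the global measures are Tamagawa measures, and the real torus has volume $1$. The factor $A_v$ is the integral of the normalised matrix coefficient of $\varphi_v$ over the Bessel subgroup, against its character. The unipotent part is a stable integral.

By the $q$-expansion principle, for algebraic $\xi$ we have $\omega\otimes\xi=(2\pi i)^3F_\xi(Z)dZ$, where $F_\xi$ has algebraic Fourier coefficients. Let $\varphi$ be the adelic form of $F_\xi$, translated at infinity by $m(T^{-1/2})$. For suitable $\xi$ we have $B(\varphi)\sim e^{-4\pi}$. By Siegel's integral,
$$A_\infty\sim\int\det(1_2-\tfrac i2X)^{-3}e^{-2\pi i\,\tr X}dX\sim\pi^5e^{-8\pi}.$$
Also $\|\omega\|^2\sim\pi^9\langle\varphi,\varphi\rangle$, since $\Sp_4(\Z)\backslash\HH_2$ has volume $\pi^3/270$. As $\zeta(2)\zeta(4)/L(1,\chi_d)\sim\pi^5$, it remains to see that the $A_p$ are algebraic.

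If $p$ does not split in $\Q(\sqrt d)$, then $A_p$ is a finite sum. If it splits, let $t$ generate the torus modulo its maximal compact subgroup. Write the unipotent radical as $U_-U_0U_+$, where $t$ acts on the factors by $p^{-1},1,p$. The stable integral of $u\mapsto\langle ut^k\xi,\xi\rangle$ is the value at $T$ of its Fourier transform, which is invariant under the elements of the Levi subgroup fixing $\xi$ and $t^k\xi$. So for $k\geq0$ it may be computed over $U_-(p^{-c-k}\Z_p)\,U_0U_+(p^{-c}\Z_p)$, with $c$ independent of $k$. It therefore equals $p^k\langle t^k\xi_1,\xi_2\rangle$ for fixed algebraic $\xi_1,\xi_2$. By Casselman's theorem on the asymptotics of matrix coefficients, this algebraic sequence eventually satisfies a linear recurrence. The same holds for $k<0$, so the convergent sum over $k$ is algebraic.
\end{proof}

\subsection{The generic form}
In this subsection $\Sigma$ is any globally generic cuspidal representation of $G(\A)$ with $\Sigma_\infty=D^w$, possibly endoscopic, and $\eta$ is defined for it as in \S 2. Put $\Lambda(s,\chi)=\Gamma_\C(s)\Gamma_\C(s-1)L(s,\Sigma,\chi)$.

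Let $Y$ be a Shimura variety for $\GL_2\times_{\GL_1}\GL_2$, with its finite map $\iota(z_1,z_2)=\diag(z_1,z_2)$ to $X_K$. Let $z_3$ be the off-diagonal coordinate on $\HH_2$, and let $\eta_i$ be the coefficient of $dz_i\,d\overline z_1d\overline z_2$ in $\eta\otimes\xi$. For a Schwartz function $\Phi$ on $\A_f^2$ put
$$E^{(k)}_\Phi(z,s)=\frac{\Gamma(s+\frac k2)}{(-2\pi i)^k\pi^{s-k/2}}\sum_{(m,n)\neq0}\frac{\Phi(m,n)\,(\mathrm{Im}\,z)^{s-k/2}}{(mz+n)^k|mz+n|^{2s-k}} .$$
Let $\chi_1,\chi_2$ be Dirichlet characters. According as $\chi_1\chi_2$ is odd or even, define
$$\ZZZ(s)=\int_Y\chi_1\,\eta_3\,E_{\Phi_1}^{(1)}(z_1,s)E_{\Phi_2}^{(1)}(z_2,s)\quad\text{or}\quad\int_Y\chi_1\,\eta_1\,E_{\Phi_1}^{(0)}(z_1,s)E_{\Phi_2}^{(2)}(z_2,s),$$
using Lebesgue measure, and viewing $\chi_1$ as a function on the components of $Y$.

This is the integral of Novodvorsky and Piatetski-Shapiro. Its archimedean factor was computed by Moriyama \cite{Mo}. The result, in the form given in \cite[\S 8]{LPSZ}, is as follows. There are algebraic $\xi,\Phi_1,\Phi_2$, the Eisenstein series having characters $\chi_1\chi_2^{\pm1}$, such that for $s=\frac12$ and $s=1$,
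\begin{equation}\label{nov}
\ZZZ(s)\sim W(\eta)\,\Lambda(2s+1,\chi_1)\,\Lambda(2,\chi_2).
\end{equation}
Here $W(\eta)\neq0$ is the Whittaker coefficient of $\eta$, relative to an algebraic Whittaker functional on $\Sigma_f$ and a fixed one on $D^w$. It is the same in the odd and even cases.

In the odd case, the series $E^{(1)}_\Phi(z,\frac12)$ are holomorphic of weight $1$, with algebraic coefficients. The product of two of them with $(2\pi i)^2dz_1dz_2\otimes(2\pi i)^{-1}\partial/\partial z_3$ is an algebraic section of $\Omega^2_Y\otimes\iota^*T_X$. Its Serre duality pairing with $\eta\otimes\xi$ is $\sim(2\pi i)^{-1}\ZZZ(\frac12)$, and is algebraic \cite{Ha}, \cite{LPSZ}. Thus
\begin{equation}\label{occult}
W(\eta)\,L(2,\Sigma,\chi_1)\,L(2,\Sigma,\chi_2)\in\pi^7\,\Qbar\qquad(\chi_1\chi_2\text{ odd}).
\end{equation}

\begin{lem}\label{gennorm}
If $\chi_1\chi_2$ is odd and $\mathcal L=L(2,\Sigma,\chi_1)L(2,\Sigma,\chi_2)\neq0$, then
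$$\|\eta\|^2\sim\pi\,L(1,\Sigma,\Ad)/|\mathcal L|^2 .$$
\end{lem}
\begin{proof}
By Chen \cite[Theorem 1.1]{Ch}, the Petersson norm of the Whittaker normalised newform of $\Sigma$ is $\sim C\,L(1,\Sigma,\Ad)$, with $C$ depending only on $D^w$. With \eqref{occult}, this proves the lemma with some absolute constant $C'$ in place of $\pi$. Following the method of \cite{Ch}, we find $C'$ from an endoscopic example.

Let $f,g$ be rational newforms of weights $4,2$. Let $\Sigma$ be their generic Yoshida lift, so that $L(s,\Sigma)=L(s,f)L(s-1,g)$. Suitable $\chi_1,\chi_2$ exist by \cite{Ro}. With Petersson norms not divided by the volume, Shimura's theorems \cite{Sh} give
\begin{align*}
L(1,\Sigma,\Ad)&=L(1,f,\Ad)\,L(1,g,\Ad)\,L(3,f\times g)\sim\pi^5\langle f,f\rangle\cdot\pi^3\langle g,g\rangle\cdot\pi^5\langle f,f\rangle,\\
\mathcal L&\sim\pi^4\langle f,f\rangle\cdot\pi^2\langle g,g\rangle .
\end{align*}
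So $\|\eta\|^2\sim C'\pi/\langle g,g\rangle$.

On the other hand, the motive of $\Sigma$ in $H^3$ has rank $2$. Restriction to $Y$, followed by integration over $z_1$, maps it to $M(g)(-1)$. For a suitable rational $\xi$ this map is non-zero, because $L(s,\Sigma\times g)$ has a pole \cite{Le2}. It is then an isomorphism of Betti and de Rham structures. In rank $2$ it preserves cup products, hence Hodge norms, up to a rational factor. Let $\omega_g=2\pi i\,g(z)dz$. The image of $\eta$ is $x\,\overline\omega_g$, and its algebraicity in $M(g)(-1)$ means that $x\|\omega_g\|^2\sim\pi^2$. Hence $\|\eta\|^2\sim\pi^4/\|\omega_g\|^2\sim\pi^2/\langle g,g\rangle$, and $C'\sim\pi$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{deligne}}
Lemmas \ref{holnorm} and \ref{gennorm}, with $\Sigma=\Pi^w$ and $(\chi_1,\chi_2)=(1,\chi_d)$, give $\|\omega\|^2/\|\eta\|^2\sim\pi^{-2}L^+L^-$, since $L^\pm$ are real. Substituting this and Proposition \ref{ratio} into Lemma \ref{linalg}, we find
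$$L^{\pm}\sim\pi^4c^{\pm}.$$
Then \eqref{occult} gives
\begin{equation}\label{W}
W(\eta)\sim(\pi\,c^+c^-)^{-1}.
\end{equation}
For any Dirichlet character $\chi$, apply \eqref{occult} to $(\chi,\chi_d)$ if $\chi$ is even, and to $(1,\chi)$ if it is odd. This shows that $L(2,F,\chi)\in\Qbar\,\pi^4c^{\chi(-1)}$, and Theorem \ref{deligne} is proved.

\section{A non-critical value}
Here we prove Theorem \ref{beilinson}. We assume only $(*)$. Both sides of \eqref{W} are unchanged, up to $\sim$, by a quadratic twist, so it still holds.

By Radziwi{\l}{\l} and Yang \cite{RY}, there is a non-trivial even character $\chi$ with $L(2,F,\chi)\neq0$. By Theorem \ref{deligne}, $\Lambda(2,\chi)\sim\pi c^+$. By the functional equation, $\Lambda(3,1)\sim\Lambda(1,1)\sim\pi^{-1}L'(1,F)$. So \eqref{nov}, for $(\chi_1,\chi_2)=(1,\chi)$, and \eqref{W} give
\begin{equation}\label{Zone}
\ZZZ(1)\sim\frac{L'(1,F)}{\pi\,c^-}.
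\end{equation}

The functional equation of the Eisenstein series exchanges $s=1$ with $s=0$, and preserves the algebraicity of $\Phi$. So Kronecker's second limit formula provides $\Qbar$-linear combinations $u_1,u_2$ of Siegel units such that
$$\log|u_1|=E^{(0)}_{\Phi_1}(z_1,1),\qquad d\log u_2=2\pi i\,E^{(2)}_{\Phi_2}(z_2,1)\,dz_2 .$$
Let $z_0=\iota_*\{u_1,u_2\}\in H^4_{\mathcal M}(X_K,\Q(3))\otimes\Qbar$.

We use the description of Deligne cohomology by tempered currents, due to Burgos Gil, Cauchi, Lemma and Rodrigues Jacinto \cite{BCLR}. It allows a regulator to be paired with the rapidly decreasing closed form $\eta\otimes\xi$. On the $\Pi_f$-part this pairing is the cup product. The current attached to $z_0$ is, up to an algebraic factor,
$$2\pi i\,\iota_*\left(\log|u_1|\,d\arg u_2-\log|u_2|\,d\arg u_1\right).$$
Since $\eta$ has type $(1,2)$, only the $(1,0)$-parts of the $d\arg u_i$ contribute. By Stokes's theorem, applied to $\log|u_1|\log|u_2|\,\iota^*(\eta\otimes\xi)$, the two terms contribute equally. So the pairing is $\sim\pi^2\ZZZ(1)$.

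The vector $\xi$ is the image of the new vector under a Hecke correspondence with algebraic coefficients. Let $z\in H^4_{\mathcal M}(X,\Q(3))\otimes\Qbar$ be the image of $z_0$ under the transposed correspondence. Then by \eqref{Zone},
$$\int_Xr_F(z)\wedge\eta\sim\frac{\pi\,L'(1,F)}{c^-}.$$

It remains to pair $\eta$ with a generator $b$ of $\mathcal B$. If $b_1,b_2$ is a basis of $M_B^+$, then $b$ is defined by $\omega_1^+\wedge b=(2\pi i)^4\,b_1\wedge b_2$. By \eqref{cdet}, $\omega_1^+\wedge\omega_2^+\sim\pi^6c^-\,b_1\wedge b_2$, so $b\sim\omega_2^+/(\pi^2c^-)$. Since $\int_X\omega_2^+\wedge\eta=\frac12\int_X\omega_2\wedge\eta\sim\pi^3$, we get
$$\int_Xb\wedge\eta\sim\frac{\pi}{c^-}.$$
Therefore $r_F(z)\sim L'(1,F)\,b$, which is Theorem \ref{beilinson}.

\end{document}
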